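\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lm}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Notation}[Thm]{Notation}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\a{\alpha}
\def\b{\beta}
\def\c{\gamma}
\def\eps{\varepsilon}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\fh{\mathfrak h}
\def\fk{\mathfrak k}
\def\fn{\mathfrak n}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cO{\mathcal O}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\het}{ht}

\title{The Artin Groups of Affine Type Are Linear}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

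\begin{abstract}
Every Artin group of affine type is shown to embed in a compact unitary group
${\rm U}(N)$. We first construct a faithful representation of finite rank over
the group algebra of a free group. It is a module for an algebra of
Birman--Murakami--Wenzl type from which the cubic relation has been omitted.
We then prove that a countable group of matrices over a free group algebra
which preserves a definite form stays faithful under a suitable
finite-dimensional specialization of the free group.
\end{abstract}

\maketitle

{\sc keywords:} affine Artin group, BMW algebra, free group algebra,
Lawrence--Krammer representation, linear group, loop algebra, polynomial
identity, root system

\section{Introduction}

Bigelow \cite{Big} and Krammer \cite{Kra} proved that the braid groups are
linear. Cohen and Wales \cite{CW} and Digne \cite{Dig} extended this to all
Artin groups of spherical type. The representation used for braid groups
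factors through the Birman--Murakami--Wenzl algebra (BMW algebra); see
\cite{Zin}. Cohen, Gijsbers, and Wales introduced BMW algebras for other
simply laced diagrams in \cite{CGW}. In \cite{CGWD} they determined the
algebra of type ${\rm D}_n$, and so obtained a family of representations of
the Artin group that includes the faithful one.

The next class of Artin groups is that of affine type. Their word problem was
solved by McCammond and Sulway \cite{MS}, and Paolini and Salvetti \cite{PS}
proved the $K(\pi,1)$ conjecture for them. The groups of types
$\widetilde{\rm A}_n$ and $\widetilde{\rm C}_n$ are linear because they embed
in braid groups \cite{KP,All}. Paris \cite{Par} constructed Lawrence--Krammer
representations beyond spherical type, and Castella \cite{Cas} classified them
for simply laced affine diagrams. These have infinite dimension, and what is
proved there is faithfulness on the Artin monoid. The recent paper
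\cite{HNRSV} records as open whether all affine Artin groups are linear, or
even residually finite. We settle this problem.

\begin{Thm}\label{th:main}
Every Artin group of affine type is isomorphic to a subgroup of a compact
unitary group ${\rm U}(N)$. In particular, it is linear over $\C$.
\end{Thm}

The faithful representation that we find has its coefficients in the group
algebra $\C[F]$ of a free group. This ring embeds in no matrix algebra over a
field, and a representation $\rho$ of $F$ of finite degree is never injective
on $\GL_2(\C[F])$. The following result shows that unitarity removes the
obstruction. Definite forms are introduced in Definition \ref{df:definite};
the identity matrix is an example.

\begin{Thm}\label{th:special}
Let $F$ be a free group of finite rank and let $\Omega$ be a definite form on
$\C[F]^N$. There is an integer $d$ with the following property. For each
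countable subgroup $\Gamma$ of $\GL_N(\C[F])$ preserving $\Omega$, there is
$\rho:F\to{\rm U}(d)$ such that $g\mapsto g(\rho)$ maps $\Gamma$ injectively
into a conjugate of ${\rm U}(Nd)$.
\end{Thm}

The usual properties of finitely generated linear groups follow.

\begin{Cor}\label{cor:main}
An Artin group of affine type is residually finite and Hopfian. Each of its
subgroups is virtually solvable or contains a free group of rank $2$.
\end{Cor}

\section{Overview}

Section \ref{sec:algebra} fixes notation and defines an algebra $\cB$ by two
relations of BMW type. We will construct two $\cB$-modules, $V$ and $M$.

The module $V$ has infinite rank, and its faithfulness is proved by
positivity, in the spirit of Krammer \cite{Kra} and H\'ee \cite{Hee}. Their
argument passes from the monoid to the group by means of a Garside element,
which the affine Artin monoid lacks. Section \ref{sec:reduction} provides a
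substitute. We write a group element with as few negative reduced factors as
possible, and show that a root can then be carried through the whole word. In
Section \ref{sec:V} this produces a pole in a matrix entry.

Theorem \ref{th:special} is proved in Sections \ref{sec:width} and
\ref{sec:special}, which are independent of the rest. The leading term of an
isometry turns out to be a noncommutative polynomial of bounded width. Such a
polynomial cannot vanish on all matrices of a certain fixed size, however
large its degree.

The module $M$ has finite rank over a free group algebra and carries a
definite form. It is built in Section \ref{sec:M} from a principal series of
the affine Hecke algebra, by a variant of the Long--Moody construction
\cite{Long}. In Section \ref{sec:conclusion} we transfer faithfulness from $V$
to $M$ and prove Theorem \ref{th:main}. The transfer follows the strategy of
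\cite{CGWD}: a spanning set of monomials is found by rewriting, and its
independence is checked at the Brauer specialization.

\section{Affine Roots and an Algebra of BMW Type}\label{sec:algebra}

Let $\Phi_0$ be a root system of type ${\rm D}_n$ $(n\ge4)$ or ${\rm E}_n$
$(n=6,7,8)$ in a Euclidean space $E$, with roots of square norm $2$. The set
$\Phi$ of \emph{roots} consists of the affine functions $a=\bar a+k\delta$ on
$E$, where $\bar a\in\Phi_0$, $k\in\Z$, and $\delta$ is the constant function
$1$. Put $\widehat\Phi=\Phi\cup\Z\delta$ and $(a,b)=(\bar a,\bar b)$. The zero
set of a root is a \emph{wall}. For an alcove $C$, let $\Phi_C$ be the set of
roots positive on $C$. The fundamental alcove has positive roots $\Phi^+$ and
simple roots $\a_i$. We write $\b\le\c$ if $\c-\b$ is a nonnegative
combination of the $\a_i$, and $i\sim j$ if the nodes $i,j$ are adjacent. The
notation $i\not\sim j$ is reserved for distinct nodes. The affine Weyl group
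$W$ has generators $r_i$ and reflections $r_a$, and the Artin group $A$ has
generators $\sigma_i$. All modules for $A$ will be right modules.

\begin{Notation}\label{not:fold}
Let $G$ be trivial, or a group of diagram automorphisms of $\Phi_0$ of order
$2$ (types ${\rm D}_n$, ${\rm E}_6$) or $3$ (type ${\rm D}_4$). The walls cut
out an affine reflection arrangement on the fixed space $E^G$. For $G\ne1$ its
type is $\widetilde{\rm B}_{n-1}$, $\widetilde{\rm F}_4$, or
$\widetilde{\rm G}_2$, respectively. Its alcoves correspond to the $G$-stable
alcoves of $E$, and each of its walls is cut out by one $G$-orbit of mutually
orthogonal walls of $E$. Let $A_G$ be its Artin group. Sending each generator
to the product of the $\sigma_i$ over the corresponding orbit of nodes gives a
homomorphism $A_G\to A$, which we do not assume to be injective.
\end{Notation}

\begin{Def}\label{df:B}
Let $\cO$ be the localization of $\Q[v]$ at $(v-1)$. Put $\eps=v-v^{-1}$ and
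$e_i=\sigma_i-\sigma_i^{-1}-\eps$. The algebra $\cB$ is the quotient of
$\cO[A]$ by the relations
\[
e_ie_j=0\quad(i\not\sim j),\qquad
e_ie_j=-\eps\,e_i\sigma_j\sigma_i\quad(i\sim j).
\]
\end{Def}

In the notation of \cite{CGWD} we have $m=-\eps$, the generator called $e_i$
there is our $e_i/m$, and the second relation is (RNerr). We impose no
polynomial relation on $\sigma_i$. The next lemma will be used to verify the
relations.

\begin{Lm}\label{lm:triple}
Let $\sigma,\sigma'$ be automorphisms of a vector space, and put
$e=\sigma-\sigma^{-1}-\eps$ and $e'=\sigma'-\sigma'^{-1}-\eps$.
\begin{enumerate}[(i)]
\item Let $P$ be a subspace with an automorphism $\tau$, and let $p\mapsto p'$
and $p\mapsto p''$ be linear maps on $P$ such that
\begin{align*}
p\sigma&=p\tau,& p'\sigma&=p''+\eps p',& p''\sigma&=p'-\eps p\tau,\\
p'\sigma'&=(p\tau)',& p\sigma'&=p''+\eps p,& p''\sigma'&=p-\eps(p\tau)'.
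\end{align*}
Then both $\sigma\sigma'\sigma$ and $\sigma'\sigma\sigma'$ map $p,p',p''$ to
$(p\tau)',p\tau,(p\tau)''$. Moreover, $e$ maps $P+P'+P''$ into $P$, and
$pe'=-\eps p\sigma'\sigma$.
\item Suppose $\sigma\sigma'\sigma=\sigma'\sigma\sigma'$, and let $P,P'$ be
the images of $e,e'$. If the sum $P+P'+P\sigma'$ is direct, then
$ee'=-\eps e\sigma'\sigma$.
\end{enumerate}
\end{Lm}

\begin{proof}
(i). The formulas give $p\sigma'\sigma=p'$ and $p'\sigma\sigma'=p$. All
assertions follow by substitution.

(ii). The braid relation gives $P\sigma'\sigma=P'$ and $P'\sigma\sigma'=P$.
For $p\in P$ put $p'=p\sigma'\sigma$ and $q=p'\sigma\sigma'$. Then
$p'e=(q-p)\sigma'-\eps q-(qe'+\eps p')$. This lies in $P$, so $q=p$ and
$pe'=-\eps p'$.
\end{proof}

\section{Reduction of Galleries}\label{sec:reduction}

Let $\cH$ be a set of walls of $E^G$. A \emph{gallery} of $\cH$ is a sequence
of adjacent chambers in which each step carries a sign. It is \emph{minimal}
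if it crosses no wall twice. A step \emph{crosses the root} $a$ if it passes
from $a>0$ to $a<0$. We represent a gallery by a path $x(\tau)+{\rm i}y(\tau)$
in the complement of the complexified walls. Here $x$ follows the chambers and
$y$ vanishes at the ends. At a crossing, $y$ points to the side being entered
if the step is positive, and to the other side if it is negative. We write
$\simeq$ for homotopy of such paths. When $\cH$ consists of all walls, words
in the generators of $A_G$ correspond to galleries from the fundamental
alcove, and homotopy is equality in $A_G$; see \cite{vdL}.

Suppose that the positive steps of a gallery are exactly those that move
towards a fixed chamber $D$. Then we may take $y$ to be a positive multiple of
$x_D-x$ away from the ends, where $x_D\in D$. Hence any two such galleries
with the same ends are homotopic. The same holds with the signs reversed.

We call a gallery \emph{short} if it is homotopic to $pnp'$, where $p,p'$ are
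positive and $n$ is negative and minimal. Any of the three may be empty.

Let $\xi\in E^G$ be a vector. A gallery is \emph{$\xi$-directed} if each step
across a wall not parallel to $\xi$ is positive exactly when it moves in the
direction of $\xi$. Suppose that the walls of $\cH$ parallel to $\xi$ form two
families $\cH_1,\cH_2$ with mutually orthogonal normals. Forgetting all other
walls, we obtain from a gallery $\c$ a gallery $\c_s$ of $\cH_s$ $(s=1,2)$,
its \emph{projection}.

\begin{Lm}\label{lm:levi}
In this situation the following hold.
\begin{enumerate}[(i)]
\item Two $\xi$-directed galleries with the same ends and homotopic
projections are homotopic.
\item Any two galleries of $\cH_1$ and $\cH_2$ are the projections of a
$\xi$-directed gallery with prescribed compatible ends. If both are positive
and only one end is prescribed, this gallery can be chosen positive.
\item A $\xi$-directed gallery with short projections is short.
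\end{enumerate}
\end{Lm}

\begin{proof}
(i). The complement of the complexified walls of $\cH_1\cup\cH_2$ is a
product, so the two paths are homotopic in it. Take the homotopy constant near
the ends, and add ${\rm i}Lf(\tau)\xi$, where $f\ge0$ vanishes only at the
ends. For large $L$ the result avoids all walls of $\cH$. Its boundary paths
represent the given galleries, as these are $\xi$-directed.

(ii). Choose a generic real path with the prescribed projections and ends, and
let $\xi$ determine the remaining signs. If we add a fast drift in the
direction $\xi$, all these signs become positive.

(iii). Let the projections be homotopic to $p_sn_sp_s'$. Lift $(p_1,p_2)$ from
the first chamber and $(p_1',p_2')$ to the last, with a large drift as in
(ii). Join the lifts by a straight segment with negative signs. The segment
crosses the walls not parallel to $\xi$ against the direction of $\xi$, and
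its projections are negative and minimal. Now apply (i).
\end{proof}

Let $\mathfrak g_0$ be the split real Lie algebra of type $\Phi_0$. The loop
algebra $\mathfrak g=\mathfrak g_0\otimes\R[z^{\pm1}]$ is graded by
$\widehat\Phi$. Let $\fh$ be its part of degree $0$, let $X_a$ $(a\in\Phi)$ be
root vectors, and let $H_\a$ $(\a\in\Phi_0)$ be the coroots. Let $\omega$ be
the Chevalley involution, which reverses degrees. There is a positive definite
$\omega$-invariant inner product for which the grading is orthogonal and
\[
\langle[x,y],y'\rangle=-\langle y,[\omega x,y']\rangle .
\]
For an alcove $C$, let $\fn_C$ be the sum of the parts whose degree is
positive on $C$. It is generated by the simple root vectors of $C$. The group
$G$ acts on $\mathfrak g$ compatibly with these data.

\begin{Def}
A \emph{cut} is a graded subalgebra $\fb\supseteq\fh$ such that
$\fb_{-\b}=\omega(\fb_\b^\perp)$ for all $\b\ne0$. Its \emph{inversion
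algebra} at $C$ is $\fb[C]=\fn_C\cap\omega\fb$. We write $B$ for the set of
$a\in\Phi$ with $X_a\in\fb$, so that $\Phi$ is the disjoint union of $B$ and
$-B$. A step crossing $a$ is \emph{$B$-directed} if it is negative for
$a\in B$ and positive for $a\notin B$.
\end{Def}

For instance, $\fh+\fn_D$ and $\fh+\omega\fn_D$ are cuts for each alcove $D$.
Cuts are a Lie algebra version of the biclosed sets of Dyer \cite{Dyer}. Part
(ii) below is the counterpart of the lattice theorem of Barkley and Speyer
\cite{BS}, and Lemma \ref{lm:shape} that of the classification of biclosed
sets recalled there.

\begin{Lm}\label{lm:join}
Let $C$ be an alcove.
\begin{enumerate}[(i)]
\item The map $\fb\mapsto\fb[C]$ is a bijection from the cuts to the graded
subalgebras $\fa$ of $\fn_C$ whose orthogonal complement $\fa^\perp$ in
$\fn_C$ is a subalgebra.
\item The subalgebra generated by two inversion algebras at $C$ is an
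inversion algebra.
\end{enumerate}
\end{Lm}

\begin{proof}
Let $\fa$ be a graded subspace of $\fn_C$, and let $x\in\fa$ and
$y\in\fa^\perp$ run over homogeneous elements. By adjointness, $\fa^\perp$ is
a subalgebra if and only if $[\omega y,x]\in\fa$ whenever its degree is
positive. Likewise, $\fa$ is a subalgebra if and only if
$[\omega y,x]\in\omega\fa^\perp$ whenever its degree is negative. So both are
subalgebras exactly when $\fh+\fa^\perp+\omega\fa$ is one. This proves (i).

Now let $\fa$ be generated by two inversion algebras. We verify the first
criterion by induction on the length of $x$ as an iterated bracket. It holds
for the generators. For $x=[x_1,x_2]$, the Jacobi identity and symmetry reduce
us to $[[\omega y,x_1],x_2]$. The inner bracket lies in $\fa$, in $\fh$, or in
$\omega\fa^\perp$, according to its degree. In the first two cases the result
lies in $\fa$, and in the third we apply the induction hypothesis to $x_2$.
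\end{proof}

\begin{Lm}\label{lm:shape}
Let $\fb$ be a $G$-stable cut. There are a vector $\xi\in E^G$, a partition of
the roots orthogonal to $\xi$ into orthogonal $G$-stable subsystems
$\Phi_1,\Phi_2$, and $G$-stable chambers $D_1,D_2$ of these, such that $B$
consists of
\begin{itemize}
\item the roots $a$ with $(\bar a,\xi)>0$,
\item the roots in $\Phi_1$ that are positive on $D_1$,
\item the roots in $\Phi_2$ that are negative on $D_2$.
\end{itemize}
\end{Lm}

\begin{proof}
Call $\a\in\Phi_0$ \emph{early} if $\a+k\delta\notin B$ and
$\a+(k+1)\delta\in B$ for some $k$, and \emph{late} if the opposite change
occurs. In the first case $H_\a z\in\fb$, and in the second
$H_\a z^{-1}\in\fb$. As $\fb_\delta\perp\omega\fb_{-\delta}$, early roots are
orthogonal to late roots. In particular no root is both, so membership of $B$
is monotone along each string $\a+\Z\delta$.

The set of $\a$ whose string meets $B$ is closed under addition in $\Phi_0$
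and contains $\a$ or $-\a$ for each $\a$. It is therefore parabolic, and so
equals $\{\a\mid(\a,\xi)\ge0\}$ for some $\xi$. By averaging we may take
$\xi\in E^G$. The roots orthogonal to $\xi$ are the early and the late ones.
Let $\Phi_1$ and $\Phi_2$ be the unions of the early and of the late strings.

For each chamber of $\Phi_1$, only finitely many of its positive roots lie
outside $B$. Choose $D_1$ to minimize this number. Then $B$ contains the
simple roots of $D_1$, and hence all its positive roots. The same argument
gives $D_2$. Both chambers are unique, so they are $G$-stable.
\end{proof}

We apply Lemma \ref{lm:levi} to the walls of $\Phi_1$ and $\Phi_2$ in $E^G$. A
$B$-directed gallery is $\xi$-directed. By the observation made before Lemma
\ref{lm:levi}, a $B$-directed gallery of $\Phi_1$ is homotopic to a positive
minimal gallery to $D_1$ followed by a negative minimal one. A $B$-directed
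gallery of $\Phi_2$ is homotopic to a negative minimal gallery to $D_2$
followed by a positive minimal one.

\begin{Prop}\label{prop:sort}
Let $p=(C_0,\ldots,C_m)$ be a positive gallery in $E^G$ and let $\fb_0$ be a
$G$-stable cut. Define cuts $\fb_k$ by letting $\fb_k[C_{k-1}]$ be generated
by $\fb_{k-1}[C_{k-1}]$ and the $X_a$ for the roots $a$ crossed at step $k$.
Let $n'$ be a $B_m$-directed negative minimal gallery starting at $C_m$.
\begin{enumerate}[(i)]
\item Suppose $\fb_0=\fh+\fn_D$, and let $n$ be a negative minimal gallery
from $D$ to $C_0$. Then $npn'$ is short.
\item If, in addition, $\fb_m[C_m]=0$, then $np$ is homotopic to a positive
gallery.
\item If instead $\fb_0[C_0]=\fn_{C_0}$, then $pn'$ is homotopic to a positive
gallery.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $s$ be step $k$ of $p$ and put $C=C_{k-1}$. We use the notation of Lemma
\ref{lm:shape} for $\fb_{k-1}$, and add primes for $\fb_k$. The step $s$ is
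$B'$-directed, and
\begin{equation}\label{eq:mono}
B'\cap\Phi_C\subseteq B\cap\Phi_C .
\end{equation}
Applied to the roots $\pm\a+j\delta$ with $j$ large, this gives
$\Phi_1'\subseteq\Phi_1$ and $\Phi_2\subseteq\Phi_2'$. It also shows that
$\xi$ and $\xi'$ have the same sign on the roots outside $\Phi_1\cup\Phi_2'$.

(i), (ii). We prove by induction that $n$ followed by the first $k$ steps of
$p$ is homotopic to a positive gallery followed by a gallery $\c$ with these
properties relative to $\fb_k$:
\begin{enumerate}[(a)]
\item $\c$ is $\xi$-directed;
\item $\c_1$ is negative and minimal, and starts at $D_1$;
\item $\c_2\nu$ is short for each $B$-directed gallery $\nu$ of $\Phi_2$
starting at the end of $\c_2$.
\end{enumerate}
For $k=0$ take $\c=n$. Suppose that $\c$ has been found for $k-1$. The roots
crossed by $\c_1$ lie in $B$ and are negative on $C$, so they lie in $B'$ by
\eqref{eq:mono}. Hence each step of $\c s$ across a wall outside $\Phi_2'$ is
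$B'$-directed, and (a) holds for $\c s$.

Let $\nu'$ be a negative minimal gallery of $\Phi_2'$ from $C$ to $D_2'$. It
crosses roots of $B'\cap\Phi_C$ only, so it is also $B$-directed. Consider the
projection of $\c$ to $\Phi_2'$ followed by $\nu'$. This is a $\xi$-directed
gallery of $\Phi_2'$. Its projection to $\Phi_2$ is short by (c). Its
projection to $\Phi_1\cap\Phi_2'$ is negative and minimal, because the walls
crossed by $\nu'$ there do not separate $D_1$ from $C$. By Lemma
\ref{lm:levi}(iii) the gallery is short. Every $B'$-directed gallery of
$\Phi_2'$ from $C$ is homotopic to $\nu'$ followed by a positive gallery. So
(c) holds for $\c s$.

The projection of $\c s$ to $\Phi_1'$ is $B'$-directed. It is therefore
homotopic to a positive gallery $q$ ending at $D_1'$ followed by a negative
minimal one. By Lemma \ref{lm:levi}(i), (ii), we can split off from $\c s$ a
positive lift of $q$ with empty projection to $\Phi_2'$. What remains can be
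chosen to satisfy (a), (b), and (c).

For $k=m$, the gallery $\c n'$ is $\xi$-directed with short projections, which
proves (i). If $\fb_m[C_m]=0$, then $\Phi_1=\Phi$ and $D_1=C_m$, so $\c$ is
empty. This proves (ii).

(iii). Here $\Phi_2=\Phi$ throughout. We claim that the first $k$ steps of
$p$, followed by any $B_k$-directed gallery, are homotopic to a positive
gallery. This holds for $k=0$, as then $D_2=C_0$. For the induction step, note
that $s$ followed by a $B'$-directed gallery is homotopic to $\nu'$ followed
by a positive gallery, and that $\nu'$ is $B$-directed.
\end{proof}

Each $g\in A_G$ is represented by a gallery
\begin{equation}\label{eq:word}
p_0n_1p_1\cdots n_kp_k ,
\end{equation}
with the $p_j$ positive and the $n_j$ negative and minimal. We also view it as
a gallery in $E$, by crossing the walls of each $G$-orbit one at a time. A
\emph{move} of it is a single positive step in $E$, or a whole factor $n_j$.
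For each negative move, from $C$ to $C'$ say, we fix an ordered homogeneous
basis of $\fk=\fn_C\cap\fn_{C'}$.

\begin{Def}
A \emph{trajectory} along \eqref{eq:word} is a sequence of nonzero homogeneous
elements of $\mathfrak g$, one at the start and one after each move. The
element at an alcove $C$ must lie in $\fn_C$. Across a positive step crossing
$a$, an element $x$ is followed by $({\rm ad}\,X_a)^jx$ for some $j\ge0$.
Across a negative move it is followed by $\omega(y\cdot x)$, where $y$ is an
ordered monomial in the basis of $\fk$, acting through the adjoint
representation.
\end{Def}

\begin{Prop}\label{prop:traj}
Let \eqref{eq:word} represent $g\in A_G$ with $k$ as small as possible, and
suppose $k\ge1$. Then, for any choice of the ordered bases, some $X_{\a_i}$ is
the first element of a trajectory.
\end{Prop}

\begin{proof}
Working backwards from $Z=0$ at the end, we attach a graded subalgebra
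$Z\subseteq\fn_C$ to each alcove $C$ between moves. Suppose that $Z'$ has been
attached to the end $C'$ of a move from $C$, and put $\fk=\fn_C\cap\fn_{C'}$.
For a positive step crossing $a$, put
\[
Z=\R X_a\oplus\{x\in\fk\mid({\rm ad}\,X_a)^jx\in Z'\text{ for all }j\ge0\}.
\]
This is a subalgebra by the Leibniz rule. For a negative move, let $Z$ be the
largest $\fk$-submodule of $\fn_C$ contained in
$\fk\oplus(\fn_C\cap\omega Z')$. It contains $\fk$. The submodule $Z+[Z,Z]$ is
contained in the same space, so $Z$ is a subalgebra.

In both cases a homogeneous $x\in\fn_C\setminus Z$ has a successor outside
$Z'$. For a negative move this follows from the Poincar\'e--Birkhoff--Witt
theorem. So it suffices to show that some $X_{\a_i}$ lies outside the initial
algebra $Z$. Suppose not. Then $Z=\fn_C$ at the start.

We now carry a $G$-stable cut $\fb$ forwards, keeping $\fb[C]\subseteq Z$. We
begin with $\fb[C]=\fn_C$. Along each $p_j$ we change $\fb$ as in Proposition
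\ref{prop:sort}. The inclusion is preserved, because $Z$ is a subalgebra, it
contains the $X_a$ for the roots crossed in the next step in $E^G$, and
$Z\cap\fn_{C'}\subseteq Z'$.

At a negative move $n_j$ from $C$ to $C'$, let $\fb'[C]$ be generated by
$\fb[C]$ and the inversion algebra $\fk$. Then $\fb'[C]\subseteq Z$. The set
$B'\cap\Phi_C$ is finite, so Lemma \ref{lm:shape} gives $B'=-\Phi_D$ for a
$G$-stable alcove $D$. The roots of $\fb'[C]$ form the set $\Phi_C\cap\Phi_D$,
which contains $\Phi_C\cap\Phi_{C'}$. So $D$ lies on a minimal gallery from
$C$ to $C'$. Accordingly write $n_j\simeq n_j'n_j''$, with $n_j'$ ending at
$D$. The gallery $n_j'$ crosses roots of $B'\cap\Phi_C\subseteq B$, so it is
$B$-directed. If $n_j''$ crosses $\b$, then $X_\b\in\fb'[C]\subseteq Z$, and
so $X_{-\b}\in Z'$. These $X_{-\b}$ span the inversion algebra of $\fh+\fn_D$
at $C'$. We continue with the cut $\fh+\fn_D$.

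At the end the inversion algebra is zero. Our gallery is homotopic to
\[
(p_0n_1')(n_1''p_1n_2')\cdots(n_{k-1}''p_{k-1}n_k')(n_k''p_k).
\]
By Proposition \ref{prop:sort}, the two outer brackets are homotopic to
positive galleries and the $k-1$ others are short. This contradicts the
minimality of $k$.
\end{proof}

\section{A Faithful Module}\label{sec:V}

We use the quantum affine algebra of $\Phi$ over $\Q(v)$, with generators
$E_i,F_i,K_i$ and the conventions of \cite{Lus}. Its coproduct is given by
\[
\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad
\Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i .
\]
Inverting $K_i$ in these formulas gives a second coproduct $\overline\Delta$.

Take a vector space with a basis $(h_i)$ indexed by all nodes. Define linear
forms $\pi_i$ on it by letting $\pi_i(h_j)$ be $v+v^{-1}$, $1$, or $0$,
according as $j=i$, $j\sim i$, or $j\not\sim i$. The loop version $Q$ of the
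level zero adjoint module (cf.~\cite{BFKL}) has a vector $x_\b$ of each weight
$\b\in\Phi$, and a copy $\{hz^k\}$ of this space in weight $k\delta$. The
nonzero actions of $E_i$ are
\[
x_\b\mapsto x_{\b+\a_i}\ \text{ if }(\b,\a_i)=-1,\qquad
x_{k\delta-\a_i}\mapsto h_iz^k,\qquad
hz^k\mapsto\pi_i(h)x_{k\delta+\a_i}.
\]
Those of $F_i$ are obtained on replacing $\a_i$ by $-\a_i$.

Let $Y=\bigoplus_{\b\in\widehat\Phi}Y_\b$, with $Y_\b=Q_\b\otimes Q_{-\b}$, be
the zero weight space of $Q\otimes Q$. We call $\b$ the \emph{position} of
$Y_\b$. Put
\[
y_\b=(-1)^{\het\b}x_\b\otimes x_{-\b},\qquad
y_k(h,h')=(-1)^{\het k\delta}hz^k\otimes h'z^{-k}.
\]
Let $T_i$ act on $Y$ by $(-1)^jv^{1-j(j+1)}$ on the part that lies in
$(2j+1)$-dimensional irreducible modules for $\Delta E_i,\Delta F_i$. This is
$v$ times one of Lusztig's operators, so the $T_i$ satisfy the braid relations
\cite[5.2.2, 39.4.3]{Lus}. Put $h\rho_i=h-v^{-1}\pi_i(h)h_i$. Decomposing
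tensor products of modules of dimension at most $3$, we find
\begin{equation}\label{eq:T}
\begin{aligned}
y_\b T_i&=vy_\b,\quad y_{r_i\b},\quad y_{r_i\b}+\eps y_\b
\qquad\text{for }(\b,\a_i)=0,\ 1,\ -1,\\
y_{k\delta+\a_i}T_i&=v^{-1}y_{k\delta-\a_i},\\
y_k(h,h')T_i&=v\,y_k(h\rho_i,h'\rho_i)
+v^{-3}\eps\,\pi_i(h)\pi_i(h')\,y_{k\delta-\a_i},\\
y_{k\delta-\a_i}T_i&=v^{-1}y_{k\delta+\a_i}+v^{-1}\eps\,y_k(h_i,h_i)
+\eps(1-v^{-4})\,y_{k\delta-\a_i}.
\end{aligned}
\end{equation}
Define $T_i'$ in the same way from $\overline\Delta$. On $Y$, the operator
$T_i'$ is conjugate to $T_i$ by the flip of the tensor factors, combined with
a rescaling of all $Y_{k\delta}$ by one power of $v$. In particular, for
$\b,\c\in\Phi$,
\begin{equation}\label{eq:mirror}
\text{the $(\b,\c)$ entry of $T_i'$ equals the $(-\b,-\c)$ entry of $T_i$.}
\end{equation}

The quasi-$R$-matrix $\Theta$ satisfies
$\Delta(\cdot)\Theta=\Theta\overline\Delta(\cdot)$. It equals $1$ plus terms
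that lower the weight of the first factor \cite[4.1.2]{Lus}. Its entries on
$Y$ lie in $\cO$, and it reduces to the identity at $v=1$, since it is the
universal $R$-matrix without its Cartan factor \cite[\S13]{Dri}. Let $\theta$
be the shift $y_\b\mapsto y_{\b-\delta}$, $y_k\mapsto y_{k-1}$, and let $b$ be
an indeterminate. The operator $J=\Theta^{-1}(1-b\theta)$ maps $Y_\b$ to
$\prod_{\c\le\b}Y_\c$, has the identity on its diagonal, and satisfies
\begin{equation}\label{eq:J}
T_iJ=JT_i'.
\end{equation}

\begin{Def}
Let $V$ be the free $\cO[b,t^{\pm1}]$-module on the $y_\b$ $(\b\in\Phi^+)$ and
the $y_k(h_i,h_j)$ $(k\ge1)$. Write $y_i=y_{\a_i}$. Let $\varphi_i$ kill $y_i$
and act as $T_i$ in the other positive positions. Let $c_i(\eta)$ be the
coefficient of $y_i$ in $\eta J$. We put
\[
\eta\sigma_i=\eta\varphi_i+t\,c_i(\eta)\,y_i .
\]
\end{Def}

This has the shape of the formulas in \cite{Par,Cas}, and the braid relations
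are verified as in \cite{Cas}. The difference is the presence of the positions
$k\delta$.

\begin{Lm}\label{lm:V}
These formulas make $V$ a $\cB$-module. The $e_i$ act as zero modulo
$(v-1,t-1,b)$.
\end{Lm}

\begin{proof}
We have $c_i(y_i)=1$, so $\sigma_i$ is invertible. Also $c_i(y_j)=0$ for
$j\ne i$. From \eqref{eq:J} we obtain $c_i(\eta\varphi_j)=vc_i(\eta)$ for
$i\not\sim j$. For $i\sim j$ we obtain
\[
c_i(\eta\varphi_j)=c_j(\eta\varphi_i)=c_{ij}(\eta),\qquad
c_j(\eta\varphi_i^2)=\eps c_{ij}(\eta)+c_j(\eta),
\]
where $c_{ij}(\eta)$ is the coefficient of $y_{\a_i+\a_j}$ in $\eta J$. For
$\eta=y_i$ and $\eta=y_j$ these identities are checked directly.

Let $V_{ij}$ be spanned by the $y_\b$ with $\b$ a positive root in the span of
$\a_i,\a_j$. Both sides of the braid relation for $\varphi_i,\varphi_j$ vanish
on $V_{ij}$, and in the remaining positions these maps equal $T_i,T_j$. So
they satisfy the braid relation. Now, for $i\not\sim j$ and for $i\sim j$
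respectively,
\begin{align*}
\eta\sigma_i\sigma_j&=\eta\varphi_i\varphi_j
+tv\big(c_i(\eta)y_i+c_j(\eta)y_j\big),\\
\eta\sigma_i\sigma_j\sigma_i&=\eta\varphi_i\varphi_j\varphi_i
+t\big(c_i(\eta)y_j+c_j(\eta)y_i
+c_{ij}(\eta)(y_{\a_i+\a_j}+\eps y_i+\eps y_j)\big).
\end{align*}
Both are symmetric in $i$ and $j$. So $V$ is an $A$-module.

To check the relations of $\cB$, extend scalars to $\Q(v,b,t)$. On $V_{ij}$
they are clear for $i\not\sim j$. For $i\sim j$ they follow from Lemma
\ref{lm:triple}(i) with $\tau=t$, as $c_i(y_i\varphi_j)=0$ gives
$c_i(y_{\a_i+\a_j})=-\eps$. The central element $\sigma_i\sigma_j$,
respectively $(\sigma_i\sigma_j)^3$, of $\langle\sigma_i,\sigma_j\rangle$ acts
on $V_{ij}$ by $tv$, respectively $t^2$. On $V/V_{ij}$ it acts locally
finitely and without $t$. So $V\cong V_{ij}\oplus V/V_{ij}$ for this subgroup.

On $V/V_{ij}$, the image of $e_i$ is the $v^{-5}$-eigenspace of $T_i$. It has
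one basis vector for each $k\ge1$, a combination of $y_{k\delta\pm\a_i}$ and
$y_k(h_i,h_i)$ whose three coefficients are nonzero at $v=1$. For
$i\not\sim j$ the operator $T_j$ acts on it by $v$, so $e_ie_j=0$. For
$i\sim j$ the sum in Lemma \ref{lm:triple}(ii) is direct. Indeed, at $v=1$ the
roots occurring in its three summands are $k\delta\pm\a_i$, $k\delta\pm\a_j$,
and $k\delta\pm(\a_i+\a_j)$.

Finally, modulo $(v-1,t-1,b)$ we have $J=1$ and $\sigma_i^2=1$.
\end{proof}

From now on we label positions absolutely along a gallery. At the image of the
fundamental alcove under $w\in W$, the position $\b$ is renamed $w\b$. Then
$V$ consists, at an alcove $C$, of the positions positive on $C$. At a step
crossing $a$, the operator $T_i$ changes positions by nonnegative multiples of
$a$, and $T_i'$ by nonpositive multiples. For the rest of this section we
specialize $v$ to a transcendental real number greater than $1$.

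\begin{Lm}\label{lm:lead}
Let $n$ be a negative minimal gallery, and let $N$ be the set of roots that it
crosses. The matrix of $tn$ is polynomial in $t$. Its value $L(n)$ at $t=0$
has nonzero entries only at places $(\b,-\c)$ where $\b,\c\in N$ and $\c-\b$
is nonnegative on both end alcoves. If $\b,\c\in N$ and $\c=\b+j\delta$ with
$j\ge0$, the entry is a polynomial in $b$ of degree $j$ with positive leading
coefficient.
\end{Lm}

\begin{proof}
Let $w$ be the inverse gallery. It is positive and crosses roots
$a_1,\ldots,a_m$, which form the set $I=-N$. An element of $\widehat\Phi$ that
is a nonempty sum of members of $I$ lies in $I$. Let $U_k,U_k',\psi_k$ be the
operators $T_i,T_i',\varphi_i$ at step $k$, and let $J_k$ be $J$ after step
$k$. Let $K$ be the $I\times I$ block of
\[
J_0U_1'\cdots U_m'=U_1\cdots U_mJ_m .
\]
The two expressions show that $K(\b,\c)\ne0$ only if $\b-\c$ is nonnegative on
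both end alcoves. The diagonal entries of $K$ are positive and constant along
strings.

The product $\psi_1\cdots\psi_m$ kills the positions in $I$. It is triangular
and injective on the span of the positions that are positive at both ends.
Divide the rows $I$ of the matrix of $w$ by $t$, and put $t=0$. The result is
block triangular. Its diagonal blocks are this injective map and an
$I\times(-I)$ block $K'$. We claim that $K'(\b,-\c)=vK(\b,\c)$.

By definition,
\[
K'(\b,-\c)=\sum_k(\psi_1\cdots\psi_{k-1}J_{k-1})(\b,a_k)\;
(\psi_{k+1}\cdots\psi_m)(-a_k,-\c).
\]
The operators $\psi_jJ_j$ and $J_{j-1}U_j'$ agree on $V$ in the columns $a_k$
with $k>j$, and these columns of $U_j'$ involve only rows of the same kind. So
the first factor equals $(J_0U_1'\cdots U_{k-1}')(\b,a_k)$. All intermediate
positions in the second factor lie in $-I$. By \eqref{eq:mirror} it equals
$(U_{k+1}'\cdots U_m')(a_k,\c)$.

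Now consider a sequence of positions contributing to column $\c\in I$ of
$U_1'\cdots U_m'$. It stays in $I$, so it starts positive and ends negative.
Its sign on the current alcove can change at step $k$ only if it sits at $a_k$
during that step. So this happens for exactly one $k$, and that step has
weight $v^{-1}$. This proves the claim.

The rescaled matrix of $w$ is thus injective at $t=0$. Its inverse exists over
the Laurent polynomials in $t$, so the inverse is polynomial in $t$. It
follows that $tn$ is polynomial and that $L(n)$ is $K'^{-1}$, extended by
zero. This gives the assertion on the support. Finally, $K(\b,\c)$ has degree
at most $1$ in $b$, and involves $b$ only if $\c\le\b-\delta$ at the first
alcove of $w$. The coefficient of $b$ in $K(\b,\b-\delta)$ is $-K(\b,\b)$. So
$K^{-1}(\b,\b-j\delta)$ has leading term $b^j/K(\b,\b)$.
\end{proof}

\begin{Lm}\label{lm:pos}
Let $n$ be a negative minimal gallery from $C$ to $C'$. For large real $b$,
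the matrix $L(n)$ is nonnegative. Moreover, $\fk=\fn_C\cap\fn_{C'}$ has an
ordered homogeneous basis such that $L(n)(\b,-\c)>0$ whenever a trajectory can
pass from degree $\b$ to degree $-\c$ across $n$.
\end{Lm}

\begin{proof}
Choose a generic line through points $x\in C$ and $x'\in C'$. Take an alcove
$D$ on it far beyond $x$, and an alcove $D'$ far beyond $x'$. Then
$n\simeq p\tilde np'$, where all three follow the line: $p$ is positive from
$C$ to $D$, $\tilde n$ is negative from $D$ to $D'$, and $p'$ is positive from
$D'$ to $C'$. Hence $L(n)=\varphi(p)L(\tilde n)\varphi(p')$, where $\varphi$
denotes the value at $t=0$.

A term contributing to the entry $(\b,-\c)$, where $\b,\c\in N$, passes
through positions $\b,\b_1,-\b_2,-\c$ with
$\b(x)\le\b_1(x)\le\b_2(x)\le\c(x)$. So $\b_1$ and $\b_2$ lie in the finite
set $\Xi$ of roots $a$ with $0<a(x)\le\max_{\c\in N}\c(x)$, which does not
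depend on $D,D'$. Take $D$ and $D'$ so far out that each member of $\Xi$, and
each nonconstant difference of two members, changes sign between them. By
Lemma \ref{lm:lead}, only pairs with $\b_2-\b_1\in\Z_{\ge0}\delta$ contribute,
and their entries in $L(\tilde n)$ are positive for large $b$. By
\eqref{eq:T}, the entries of $\varphi(p)$ and $\varphi(p')$ between roots are
nonnegative. So $L(n)\ge0$.

Order the basis of $\fk$ so that a monomial acts as follows. First come the
$X_a$ with $a$ crossed by $p$, in the order of crossing. Last come the
$X_{-a}$ with $a$ crossed by $p'$, in the order of crossing. All other basis
vectors come in between. Suppose that a monomial takes $X_\b$ to a nonzero
multiple of $X_\c$ with $\c\in N$. As $\fk$ is a subalgebra, all intermediate
degrees lie in $N$. Each root occurring in the monomial lies in $\Xi$, so its
middle part has degree $j\delta$ with $j\ge0$. The intermediate degrees
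therefore describe a positive term of the entry $(\b,-\c)$.
\end{proof}

\begin{Thm}\label{th:V}
If $g\in A_G$ fixes every $y_i\in V$, then $g=1$.
\end{Thm}

\begin{proof}
Suppose $g\ne1$. By the exponent sum, $g$ and $g^{-1}$ are not both positive.
So we may assume that a representative \eqref{eq:word} with least $k$ has
$k\ge1$. Choose the ordered bases and a large $b$ by Lemma \ref{lm:pos}.
Proposition \ref{prop:traj} gives a trajectory starting at some $X_{\a_i}$.
The value of $t^ky_ig$ at $t=0$ is
\begin{equation}\label{eq:leadg}
y_i\,\varphi(p_0)L(n_1)\varphi(p_1)\cdots L(n_k)\varphi(p_k).
\end{equation}
Each factor preserves the cone spanned by the $y_\b$ and the vectors
$y_j(h,h)$, and this cone contains no line. So no cancellation occurs when
\eqref{eq:leadg} is expanded by \eqref{eq:T} and Lemma \ref{lm:pos}.

The trajectory singles out a nonzero term of the expansion. This is immediate
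except where it passes through a degree $j\delta$, which can only happen
inside a positive factor. It enters there as $H_{\bar a}z^j$ on crossing a
root $a$, and can leave on crossing $a'$ only if $(a,a')\ne0$. The
corresponding coefficient in \eqref{eq:T} is a positive multiple of the square
of an expression $\pi_l(h_{l'}\rho_{i_1}\cdots\rho_{i_q})$. The diagram is a
tree, so there are alternating signs for which $h_l\mapsto\pm\bar\a_l$ turns
the $\rho_l$ into the simple reflections at $v=1$. The expression therefore
has the value $\pm(a,a')$ at $v=1$, and is nonzero at our transcendental $v$.

Thus $y_ig$ has a pole of order $k$ at $t=0$, a contradiction.
\end{proof}

\section{Polynomials of Bounded Width}\label{sec:width}

A \emph{chain of width} at most $w$ is a product $P=L_1\cdots L_l$ of matrices
with at most $w$ rows and columns, whose entries are complex linear forms in
finitely many noncommuting letters. A \emph{subchain} is a product of
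consecutive factors. A \emph{compression} of $P$ is a chain $UPU'$ of width at
most $w$ with $U,U'$ constant.

For a sequence $Z=(Z_1,\ldots,Z_l)$ of tuples of $n\times n$ matrices, put
$P(Z)=L_1(Z_1)\cdots L_l(Z_l)$. We write $P(X)$ when every $Z_i$ is the same
tuple $X$. Define
\[
R(P)=\sup_{n,Z}\frac{\rk P(Z)}n,\qquad
\varrho_d(P)=\max_{X\text{ of size }d}\frac{\rk P(X)}d .
\]
Then $\varrho_d\le\varrho_{d'}\le R$ if $d$ divides $d'$. The number
$\varrho_d(P)$ is an integer, since by Amitsur's theorem the generic
$d\times d$ matrices generate a division algebra \cite[\S3.2]{Row}. A class of
chains is \emph{tame} if $\varrho_d=R$ on it for some $d$. Below, each new
value of $d$ is taken to be a multiple of the earlier ones.

\begin{Thm}\label{th:width}
For each $w$, the class of all chains of width at most $w$ is tame.
\end{Thm}

The point is that $d$ does not depend on $l$. We need three lemmas, in which
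all chains have width at most $w$. The first uses the rank increment argument
of Ivanyos, Qiao, and Subrahmanyam \cite{IQS}.

\begin{Lm}\label{lm:sparse}
Given $w,d,k$, there is $d'$ with the following property. If $X$ has size $d$,
and $Z$ has size $nd$ with $Z_i=1_n\otimes X$ for all but $k$ indices, then
$\rk P(Z)\le nd\,\varrho_{d'}(P)$.
\end{Lm}

\begin{proof}
We may take $X$ generic. It suffices to find a multiple $d_1$ of $d$,
depending only on $w,d,k$, such that $\rk P(Z)>n\rk P(X)$ implies
$\varrho_{d_1}(P)>\varrho_d(P)$. We can then replace $X$ and $Z$ by direct
sums of copies and repeat, at most $w$ times.

Regard the entries of $Z_i-X$ at the $k$ exceptional indices as variables
$y_\nu$, for which $n\times n$ matrices are substituted. Multiplying out the
other factors leaves at most $2k+1$ factors. Up to an additive constant, the
rank of their product is that of the block bidiagonal matrix formed from them
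and identity matrices. This is a pencil $B_0+\sum B_\nu y_\nu$ whose size $s$
is bounded in terms of $w,d,k$. Normalize $B_0$ to ${\rm diag}(1,0)$. Some
substitution raises the rank, so the Schur complement is a nonzero
noncommutative power series. Its coefficients are the $B_\nu^{22}$ and the
products $\pm B^{21}_{\nu_1}B^{11}_{\nu_2}\cdots B^{11}_{\nu_{m-1}}
B^{12}_{\nu_m}$. The spans of the rows of the partial products stabilize
within $s$ steps, so a word $\nu_1\cdots\nu_m$ with $m\le s+2$ has a nonzero
coefficient. Substitute $y_\nu=\sum_{\nu_j=\nu}E_{j-1,j}$, using matrix units
of size $m+1$. We obtain
\[
Z_i=1\otimes X+\sum_{j=1}^mE_{j-1,j}\otimes Y_{ij}
\quad\text{with}\quad\rk P(Z)>(m+1)\rk P(X).
\]

For any $Z$ of this shape, $P(Z)$ is block triangular with diagonal blocks
$P(X)$. Form its Schur complement with respect to a maximal invertible
submatrix of each diagonal block. The inequality says that some block $(p,q)$
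of this complement is nonzero. That block is multilinear in the sequences
$(Y_{ij})_i$ for $p<j\le q$. Geometric sequences span all sequences, so we may
assume $Y_{ij}=\lambda_j^iY_j$ with $\lambda_j\ne0$. Then $Z_i=D^iZ_0D^{-i}$
for a diagonal matrix $D$ and a tuple $Z_0$. So $P(Z)$ has the same rank as
$P(Z_0D)$, and $\varrho_{(m+1)d}(P)>\varrho_d(P)$. Take $d_1=(s+3)!\,d$.
\end{proof}

Let $P=P'P''$, and let $K$ be a subspace of the space between the two factors.
We write $P'/K$ for $P'$ followed by the quotient map, and $K|P''$ for the
restriction of $P''$ to $K$. Clearly
\begin{equation}\label{eq:upper}
R(P)\le R(P'/K)+R(K|P'').
\end{equation}

\begin{Lm}\label{lm:mincut}
Given $w,d$, there is $d'$ such that for each chain $P=P'P''$ some subspace
$K$ satisfies $\varrho_d(P'/K)+\varrho_d(K|P'')\le\varrho_{d'}(P)$.
\end{Lm}

\begin{proof}
Let $X$ be the direct sum of $q>2w^3$ jointly generic tuples of size $d$, and
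put $e=qd$. The subspaces $K$ form a variety of dimension at most $w^2$. By a
dimension count, for each $K$ at most $w^2$ of the summands fail to give
$P'/K$ and $K|P''$ their maximal ranks. So, for every $K$,
\[
\rk(P'/K)(X)+\rk(K|P'')(X)>e\big(\varrho_d(P'/K)+\varrho_d(K|P'')-1\big).
\]

For a linear space $\mathcal S$ of linear maps, the supremum over $n$ of $1/n$
times the largest rank in $\mathcal S\otimes M_n(\C)$ equals the minimum of
${\rm codim}\,U+\dim U\mathcal S$ over subspaces $U$ of the source
\cite{FR,IQS}. Apply this to the maps $P'(X)(1\otimes g)P''(X)$ with
$g\in M_e(\C)$. Given $U$, let $K$ be least with
$UP'(X)\subseteq K\otimes\C^e$. Then ${\rm codim}\,U\ge\rk(P'/K)(X)$ and
$\dim U\mathcal S=\rk(K|P'')(X)$. On the other hand, $g$ can be absorbed in
the last factor of $P'$. So Lemma \ref{lm:sparse} with $k=1$ bounds the
supremum by $e\varrho_{d'}(P)$. The lemma follows, as the numbers $\varrho$
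are integers.
\end{proof}

The last lemma extends the rank concentration argument of Agrawal, Gurjar,
Korwar, and Saxena \cite{AGKS} for invertible factors.

\begin{Lm}\label{lm:conc}
Given $w$, there is $k$ with the following property. Let
$A_1(y_1),\ldots,A_l(y_l)$ be matrices of size at most $w$ that depend
polynomially on disjoint sets of commuting variables. Suppose that each
product of consecutive factors has its maximal rank at the point $y^0$. Then
the values of $A_1\cdots A_l$ are spanned by those at points with $y_i=y_i^0$
for all but $k$ indices.
\end{Lm}

\begin{proof}
We use downward induction on the maximal rank $r$ of the whole product, and
may assume $r>0$. Cut the sequence, from the left, into shortest possible
intervals of maximal rank $r$, and attach the remainder to the last one. Each
resulting \emph{block} consists of one factor and at most two intervals of
rank greater than $r$. So the assertion holds for blocks. It now suffices to
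show that a linear form $\lambda$ which does not vanish on the product still
does not vanish when all but boundedly many blocks are evaluated at $y^0$.

Fix generic values in the even blocks, and factor each of them through $\C^r$.
Each odd block between two even ones then yields an $r\times r$ matrix $M_j$,
which is invertible at $y^0$. The span $S_j$ of the values of $M_1\cdots M_j$
contains $S_{j-1}M_j(y^0)$. By dimension, equality holds for all but at most
$r^2$ indices $j$. The blocks where it holds can be evaluated at $y^0$ without
making $\lambda$ vanish. Now fix generic values in the remaining odd blocks,
of which there are at most $r^2+2$, and treat the even blocks in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:width}]
We use induction on $w$. Let $\cC_r$ be the class of chains of width at most
$w$ with $R>r$, and let $\cC_r'$ be the class of their compressions. The class
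$\cC_r$ is closed under subchains, and $\cC_w$ is empty. Chains with $R=0$
need no attention. So it suffices to assume that $\cC_r$ is tame, with
$r\ge1$, and to prove that $\cC_{r-1}$ is tame.

We first show that $\cC_r'$ is tame. For this we prove, by induction on the
integer $s\ge0$, that there is $d$ such that
\begin{equation}\label{eq:s}
Q\in\cC_r'\text{ and }R(Q)>s\quad\Longrightarrow\quad\varrho_d(Q)>s .
\end{equation}
Let $Q=UPU'$ with $P\in\cC_r$. A generic tuple $X$ of the size given by the
tameness of $\cC_r$ gives every subchain of $P$ its maximal rank. If
$Q\ne0$, Lemma \ref{lm:conc} shows that $Q(Z)\ne0$ for some $Z$ differing from
$X$ at boundedly many indices. Lemma \ref{lm:sparse} then gives \eqref{eq:s}
for $s=0$.

Let $s\ge1$. By induction we may assume that $\varrho_d<s$ implies
$\varrho_d=R$ on $\cC_r'$. Let $V_0,\ldots,V_l$ be the spaces between which
the factors of $P$ act. Let $V_i^+$ be spanned by the images of the
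coefficients of $UL_1\cdots L_i$, and let $V_i^-$ be the common kernel of the
coefficients of $L_{i+1}\cdots L_lU'$. We may replace $Q$ by the induced chain
on the spaces $V_i^+/(V_i^+\cap V_i^-)$. Its subchains lie in $\cC_r'$. The
product between the first and the last of these spaces that have dimension $w$
equals a subchain of $P$. So $Q$ is a product of at most five pieces: a member
of $\cC_r$, two single factors, and two chains of width less than $w$. Single
factors form a tame class by Lemma \ref{lm:sparse}. Hence we can choose $d$,
independently of $Q$, such that each piece has $\varrho_d>s$.

Let $Q'$ and $Q''$ be adjacent subchains of $Q$ with $\varrho_d>s$. We claim
that $\varrho_{d'}(Q'Q'')>s$, with $d'$ from Lemma \ref{lm:mincut}. Otherwise
$\varrho_d(Q'/K)+\varrho_d(K|Q'')\le s$ for some $K$. If both terms are less
than $s$, then \eqref{eq:upper} gives $R(Q)\le s$, which is false. So one term
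is $s$ and the other is $0$. If $K|Q''=0$, then $K=0$ by the construction of
the induced chain, and so $\varrho_d(Q')=s$. If $Q'/K=0$, then $K$ is the
whole space, and so $\varrho_d(Q'')=s$. Both are contradictions. Four
applications of the claim prove \eqref{eq:s}.

By Lemma \ref{lm:mincut} and \eqref{eq:upper}, the products of a bounded
number of single factors and members of $\cC_r'$ now form a tame class. Let
$r-1<R(P)\le r$. Cut $P$ into blocks as in the proof of Lemma \ref{lm:conc},
using shortest intervals with $R\le r$. Single blocks and products of two
consecutive blocks belong to such a tame class. So they have $\varrho_d=R=r$
for a fixed $d$. The Frobenius inequality
$\rk(ABC)\ge\rk(AB)+\rk(BC)-\rk B$, applied at a generic tuple, gives
$\varrho_d(P)\ge r$ by induction on the number of blocks.
\end{proof}

Let $f=\sum f_ww$ be a homogeneous noncommutative polynomial of degree $l$.
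Its \emph{flattenings} are the matrices $(f_{pq})$, where $p$ and $q$ run over
the words of lengths $j$ and $l-j$. Nisan \cite{Nis} showed that $f$ is a
$1\times1$ chain of width at most $w$ if all flattenings have rank at most
$w$. If $f\ne0$, then $R(f)=1$.

\begin{Cor}\label{cor:width}
For each $w$ there is $d$ such that no nonzero homogeneous polynomial whose
flattenings have rank at most $w$ vanishes on all tuples of $d\times d$
matrices.
\end{Cor}

\section{Proof of Theorem \ref{th:special}}\label{sec:special}

Let $F$ be free of rank $n\ge1$. Let $*$ be the conjugate-linear
anti-involution of $\C[F]$ that inverts group elements, extended to matrices
by transposition. Let $\mathbb D$ be the division closure of $\C[F]$ in the
Malcev--Neumann series ring $\C((F))$ for a bi-invariant order. By Lewin's
theorem \cite{Lew}, it is the universal field of fractions of $\C[F]$. This
means that a matrix over $\C[F]$ of rank $r$ over $\mathbb D$ factors through
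$\C[F]^r$; see \cite[Chapter 7]{Cohn}.

Consider an expression $X_1X_2^{-1}X_3$ in matrices over $\C[F]$. If it is
zero over $\mathbb D$, then its value is zero at each finite-dimensional
representation $\rho$ for which $X_2(\rho)$ is invertible. Indeed,
$\left(\begin{smallmatrix}X_2&X_3\\X_1&0\end{smallmatrix}\right)$ then factors
through the size of $X_2$. Sums, products, and inverses of such expressions
have the same form. So identities over $\mathbb D$ can be evaluated wherever
they are defined.

\begin{Def}\label{df:definite}
A \emph{definite form} is an $N\times N$ matrix
$\Omega=\Omega_1\Omega_2^{-1}\Omega_3$, with the $\Omega_i$ over $\C[F]$, such
that for some unitary character $\chi_0$ of $F$ the matrix $\Omega_2(\chi_0)$
is invertible and $\Omega(\chi_0)+\Omega(\chi_0)^*$ is positive definite. A
matrix $g$ \emph{preserves} $\Omega$ if $g\Omega g^*=\Omega$.
\end{Def}

If $\Omega$ is definite, so is $\Omega^{-1}$, and $g^\vee=(g^*)^{-1}$
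preserves $\Omega^{-1}$ when $g$ preserves $\Omega$. Call
$\rho:F\to{\rm U}(d)$ \emph{good} if $\Omega_2(\rho)$ is invertible and
$\Omega(\rho)+\Omega(\rho)^*$ is positive definite. For each $d$, the good
representations form a nonempty open subset of ${\rm U}(d)^n$, and this set is
Zariski dense in $\GL_d(\C)^n$. As $F$ is residually finite, it follows that
for each $c$ some good $\rho$ is injective on the elements of $\C[F]$ of
degree at most $c$. Here degree refers to word length. In particular, for row
vectors $\xi$ over $\C[F]$,
\begin{equation}\label{eq:aniso}
\xi\Omega\xi^*=0\quad\Longrightarrow\quad\xi=0 .
\end{equation}

View $M=\C[F]^N$ as the space of finitely supported functions on the vertices
of the Cayley tree, on which $F$ acts from the left. Let $M(S)$ be the
subspace supported in $S$. For a directed edge $e$, let $\bar e$ be its
reverse and let $S_e$ be the half-tree to which it points. For $j\ge0$, let
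$S_e^j$ be the set of vertices of $S_e$ at distance at least $j$ from the head
of $e$. It is a finite union of half-trees. Let $S_e^{-j}$ be the complement
of $S_{\bar e}^j$.

Write $(\xi,\eta)$ and $\langle\xi,\eta\rangle$ for the coefficients of $1$ in
$\xi\eta^*$ and in $\xi\Omega\eta^*$. Right multiplication by an element of
$F$ on $\C((F))$ commutes with restriction to $S_e$ up to an operator of
finite rank. This property passes to sums, products, and inverses, and so to
$\mathbb D$; cf.~\cite{DR,Lin}. Hence $\langle\,,\rangle$ has finite rank on
$M(S_{\bar e})\times M(S_e)$. As there are finitely many orbits of edges, we
obtain constants $\nu$ and $c$, depending only on $\Omega$, with the following
properties.
\begin{enumerate}[(a)]
\item The restrictions to $M(S_e)$ of the functionals
$\langle\xi,\cdot\rangle$ with $\xi\in M(S_{\bar e})$ form a space of
dimension at most $\nu$.
\item Each finitely supported functional in this space vanishes on
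$M(S_e^c)$.
\end{enumerate}
The same holds for the functionals $\langle\cdot,\xi\rangle$.

Let $g$ preserve $\Omega$, and let $j\ge0$. We interpolate between the support
of $\xi$ and that of $\xi g$ by means of the spaces
\[
X_e=M(S_e^j)+\big(M(S_e^{-j})\cap M(S_e)g^{-1}\big).
\]
They are permuted by $F$, and $X_f\subseteq X_e$ if $S_f\subseteq S_e$. For a
vertex $x$, let $Z_x$ be the intersection of the $X_e$ over the edges with
head $x$.

\begin{Lm}\label{lm:slab}
The dimension of $Z_x$ is bounded in terms of $\Omega$ alone.
\end{Lm}

\begin{proof}
We may take $x=1$. For each edge $e$ with head $1$, choose a linear
decomposition $\xi=\xi_e'+\xi_e''$ of the elements of $Z_1$ according to the
two summands of $X_e$. Let $Z$ consist of the $\xi$ for which all $\xi_e'$ and
$\xi_e''g$ are orthogonal to $M(S_{\bar e})$ on both sides under
$\langle\,,\rangle$. By (a), its codimension in $Z_1$ is at most $8n\nu$.

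Let $\xi\in Z$. As $g$ is an isometry, $\xi_e''$ is orthogonal to all vectors
supported far enough inside $S_{\bar e}$. It is supported outside
$S_{\bar e}^j$. Applying (b) to each half-tree of $S_{\bar e}^j$, we find that
$\xi_e''$ is orthogonal to $M(S_{\bar e}^{j+c})$ on both sides.

Now let $h\in F$ have length greater than $c$, and let $\eta\in hZ$. Let $e$
and $f$ be the end edges of the geodesic between $1$ and $h$, directed towards
$1$ and $h$ respectively. Then $S_f\subseteq S_{\bar e}$,
$S_f^j\subseteq S_{\bar e}^{j+c}$, and $S_e^j\subseteq S_{\bar f}^{j+c}$. So
$\langle\xi_e',\eta_f'\rangle$ and
$\langle\xi_e'',\eta_f''\rangle=\langle\xi_e''g,\eta_f''g\rangle$ vanish by
the definition of $Z$. The two mixed terms vanish by the previous paragraph.
Hence $\langle\xi,\eta\rangle=0$.

It follows that $\xi\Omega\xi^*$ is an element of $\C[F]$ of degree at most
$c$ for each $\xi\in Z$. Choose a good $\rho$, of degree $d_0$ say, that is
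injective on such elements. If $\xi(\rho)=0$, then $\xi\Omega\xi^*=0$, so
$\xi=0$ by \eqref{eq:aniso}. Thus $\dim Z\le Nd_0^2$.
\end{proof}

\begin{Prop}\label{prop:flat}
Let $g\in\GL_N(\C[F])$ preserve $\Omega$ and have degree $l\ge1$. View the
part of degree $l$ of an entry of $g$ as a polynomial in the $2n$ letters. Its
flattenings have rank bounded in terms of $\Omega$ alone.
\end{Prop}

\begin{proof}
Let $X_e^\vee$ and $Z_x^\vee$ be the spaces defined by $g^\vee$, with the same
$j$. We have $(\xi g,\eta g^\vee)=(\xi,\eta)$. All spaces in the definition of
$X_e$ lie between $M(S_e^L)$ and $M(S_e^{-L})$ for large $L$, and these two
differ by a finite dimension. So annihilators under $(\,,)$ exchange their
sums and intersections. By the modular law, the annihilator of $X_e$ is
$X_{\bar e}^\vee$. The sum of the $X_f$ over the edges $f$ leaving $x$ contains
all vectors supported outside a finite set. So its codimension in $M$ is
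$\dim Z_x^\vee$.

Let $e$ have head $x$, and let $\Sigma$ be the sum of the $X_f$ over the edges
$f\ne\bar e$ leaving $x$. Then
$X_e\cap(\Sigma+X_{\bar e})=\Sigma+(X_e\cap X_{\bar e})$, and
$X_e\cap X_{\bar e}\subseteq Z_x$. Therefore
\begin{equation}\label{eq:dim}
\dim X_e/\Sigma\le\dim Z_x^\vee+\dim Z_x .
\end{equation}

Consider the flattening in which $p$ has length $j+1$ and $q$ has length
$l-j-1\ge1$. Divide it into $4n^2$ blocks according to the last letter of $p$
and the first letter of $q$. Only reduced words $pq$ matter. In a given block,
all $p^{-1}$ lie in $S_e^j$ for one edge $e$ leaving $1$, and all $q$ lie in
$S_{\bar e}$. For suitable standard basis vectors $\mathbf u,\mathbf u'$, the
entries of the block are
\[
(p^{-1}\mathbf u\,g,\ q\mathbf u')=(p^{-1}\mathbf u,\ q\mathbf u'g^*).
\]
Here $p^{-1}\mathbf u\in X_e$. Let $f$ be one of the edges in the definition
of $\Sigma$. The vector $q\mathbf u'g^*$ annihilates $M(S_f)g^{-1}$ because
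$q\notin S_f$. It annihilates $M(S_f^j)$ because $S_f^j$ has distance greater
than $l$ from $q$. So it annihilates $\Sigma$. The rank of the block is
therefore bounded by \eqref{eq:dim} and Lemma \ref{lm:slab}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:special}]
Let $d_1$ be given by Corollary \ref{cor:width} for the bound of Proposition
\ref{prop:flat}, and put $d=2nd_1$. Let $g\ne1$ preserve $\Omega$. We claim
that $g(\rho)\ne1$ for some $\rho:F\to\GL_d(\C)$. This is clear if $g$ is
constant. Otherwise let $l$ be its degree, and let $f\ne0$ be the part of
degree $l$ of an entry. There are invertible matrices $Y_x$ of size $d_1$, one
for each of the $2n$ letters $x$, with $f(Y)\ne0$.

Use block matrices with blocks of size $d_1$ indexed by the letters. Let
$\iota_x$ be the block column with an identity at $x$ and zeros elsewhere. Let
$\pi_x$ be the block row with a zero at $x^{-1}$ and identities elsewhere. For
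$z\in\C^*$ put
\[
\rho_z(x)=1+\iota_x(zY_x-1)\pi_x
+\iota_{x^{-1}}(z^{-1}Y_{x^{-1}}^{-1}-1)\pi_{x^{-1}} .
\]
Then $\rho_z(x)\rho_z(x^{-1})=1$. For a reduced word $x_1\cdots x_l$, the
coefficient of $z^l$ in its image is
$\iota_{x_1}Y_{x_1}\cdots Y_{x_l}\pi_{x_l}$. So the blocks of the coefficient
of $z^l$ in our entry of $g(\rho_z)$ add up to $(2n-1)f(Y)\ne0$. This proves
the claim.

The unitary $\rho$ with $g(\rho)=1$ thus form a proper real analytic subset of
${\rm U}(d)^n$. As $\Gamma$ is countable, some good $\rho$ avoids all these
sets. The image of $\Gamma$ preserves the positive definite Hermitian matrix
$\Omega(\rho)+\Omega(\rho)^*$.
\end{proof}

\section{A Unitary Module}\label{sec:M}

Let $\Pi$ be the set of positive roots of $\Phi_0$, with highest root
$\vartheta$. For $\c$ in the root lattice, let $z_\c\in W$ be the translation
$a\mapsto a+(a,\c)\delta$. Choose a unitary character $\mu$ of the group of
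translations fixing $\vartheta$, with algebraically independent values on a
basis. Let $\Q(\mu)$ be the field of its values. In this section $v$ is a
complex number of modulus $1$, transcendental over $\Q(\mu)$ and close to $1$.
Thus $\bar\eps=-\eps$.

Let $H$ be the space induced from $\mu$ to $W$. It is spanned by unit vectors
$f_y$ $(y\in W)$, those for distinct cosets being orthogonal. Let $H_\b$ be
spanned by the $f_y$ with $y\vartheta=\b$. It has finite dimension, and
$H=\bigoplus_{\b\in\Phi}H_\b$. Translations act by $f_y\mapsto f_{yz}$. Fix
$u=z_\c$ with $(\vartheta,\c)=1$. Then $u$ maps $H_\b$ onto $H_{\b+\delta}$,
and $H$ is free of finite rank over $\C[u^{\pm1}]$. Each $z_\c$ acts as
$u^{(\vartheta,\c)}$ times a value of $\mu$. We also let $W$ act on the right,
by $f_yw=f_{w^{-1}y}$.

For a positive system $\Pi'$ of $\Phi_0$, put
\[
f_yT_i^{\Pi'}=\begin{cases}
f_{r_iy}&\text{if }\overline{y^{-1}\a_i}\in\Pi',\\
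f_{r_iy}+\eps f_y&\text{otherwise.}\end{cases}
\]
This is Lusztig's periodic module \cite{Lus80}. On each coset of a rank two
parabolic subgroup it is the regular module of the Hecke algebra. So the braid
relations and $T^2=\eps T+1$ hold. The adjoint of $T_i^{\Pi'}$ is the inverse
of $T_i^{-\Pi'}$. In this section $T_i$ stands for $T_i^\Pi$. It commutes with
$u$. On $H_\b$ it equals $r_i$ if $(\b,\a_i)>0$ and $r_i+\eps$ if
$(\b,\a_i)<0$. It preserves $H_\b$ if $(\b,\a_i)=0$.

Sesquilinear forms are linear in the first argument, and
$\chi^\dagger(x,y)=\overline{\chi(y,x)}$. Put
\[
p(u)=\prod_{\c\in\Pi,\ (\vartheta,\c)>0}(v^4-z_\c),\qquad L=H/p(u)H .
\]

\begin{Lm}\label{lm:chi}
There is a Hermitian matrix $S(u)$ of rational functions with denominator
$p(u)$, equal to the identity at $v=1$, with the following properties. Expand
$S$ in ascending powers of $u$ and put $\chi(x,y)=(xS,y)$ for $x,y\in H$.
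\begin{enumerate}[(i)]
\item The form $\chi$ is invariant under $u$ and the $T_i$.
\item We have $\chi(H_\b,H_\c)=0$ unless $\b\le\c$, and $\chi$ is
nondegenerate on each $H_\b$.
\item The form $h=\chi-\chi^\dagger$ factors through $L$, and $h/\eps$ is a
definite Hermitian form on $L$.
\end{enumerate}
\end{Lm}

\begin{proof}
We use the standard intertwining operators. For $\c\in\Phi_0$ put
$f_yN_\c=f_{r_ay}$, where $a$ is the least positive root with
$\bar a=-\overline{y\c}$. This operator is unitary, commutes with
translations, and satisfies $N_\c^2=z_\c$. So $J_\c=1+\eps N_\c(1-z_\c)^{-1}$
is Hermitian. Before $\mu$ is imposed, its expansion in $z_\c$ is $1+\eps O$,
where
\[
f_yO=\sum_{k:\ y(\c+k\delta)<0}f_{yr_{\c+k\delta}} .
\]
Let $\c$ be simple in $\Pi'$, and put $\Pi''=r_\c\Pi'$. Write
$T_i^{\Pi'}=r_i+\eps D'$ and $T_i^{\Pi''}=r_i+\eps D''$, with $D',D''$
diagonal. Then $D'O=OD''$. Both $r_iO-Or_i$ and $D''-D'$ multiply $f_y$ by
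$\pm1$ if $\overline{y^{-1}\a_i}=\pm\c$, and by $0$ otherwise. Hence
$T_i^{\Pi'}J_\c=J_\c T_i^{\Pi''}$.

Multiplying $J_\c$ by a Hermitian scalar, we put
\[
S_\c=\frac{1-z_\c+\eps N_\c}{v^2-v^{-2}z_\c}.
\]
Order $\Pi$ as $\c_1,\ldots,\c_m$ along a minimal gallery from $\Pi$ to
$-\Pi$, and let $S$ be the Hermitian part of $S_{\c_1}\cdots S_{\c_m}$. This
product intertwines $T_i^\Pi$ with $T_i^{-\Pi}$, which gives (i). For
$\c\in\Pi$ we have $r_ay\vartheta=y\vartheta+(\vartheta,\c)a\ge y\vartheta$.
So each $S_\c$ is triangular, and so is $S$, the mean of the product and the
reversed product. Since $S=1$ at $v=1$, we obtain (ii).

The form $\chi^\dagger$ is given by the expansion of $S$ in descending powers
of $u$. By the choice of $\mu$, the zeros $u_0$ of $p$ are distinct, even at
$v=1$. They lie on the unit circle. Partial fractions give
\[
h(x,y)=\sum_{u_0}\big(x(u_0)S_{u_0},\,y(u_0)\big),\qquad
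S_{u_0}=\lim_{u\to u_0}(1-u/u_0)S(u).
\]
Let $u_0$ be a zero of $v^4-z_\c$, and let $v$ tend to $1$. The factors other
than $S_\c$ tend to the identity, and $S_{u_0}/\eps$ tends to
$(N_\c-2)/(\vartheta,\c)$. In the limit $N_\c$ is a Hermitian involution, so
this matrix is negative definite. This proves (iii).
\end{proof}

Let $F$ be the free group on $u$ and a new letter $t$. Consider the free left
$\C[F]$-module of finite rank
\[
M=\big(\C[F]\otimes_{\C[u^{\pm1}]}H\big)\oplus\big(\C[F]\otimes_\C L\big).
\]
For $\ell\in L$ write $[\ell]$ for $1\otimes\ell$ in the second summand. We
use the same letter for $x\in H$ and for its class in $L$, and put
$\hat x=x-[x]$.

Let $\Psi$ be $\Phi^+$ or $\Phi^+\setminus\{\a_i\}$. For $x\in H_\b$,
$y\in H$, and $\ell,m\in L$, put
\begin{align*}
\Omega_\Psi(x,y)&=\sum_k\chi(x,u^ky)u^k,&
\Omega_\Psi(x,[\ell])&=\sum_{\b-k\delta\notin\Psi}h(x,u^k\ell)u^k,\\
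\Omega_\Psi([\ell],[m])&=\sum_{k\ge1}h(\ell,u^km)u^k+\frac{h(\ell,m)}{1-t},&
\Omega_\Psi([\ell],x)&=\sum_{\b+k\delta\in\Psi}h(\ell,u^kx)u^k.
\end{align*}
The sums are rational functions of $u$ with denominator $p(u)$. The rule
$\Omega_\Psi(r\xi,r'\eta)=r\Omega_\Psi(\xi,\eta)r'^*$ extends these values to
a form on $M$ with values in $\mathbb D$. We write $\Omega$ for the form with
$\Psi=\Phi^+$, and $\Omega_i$ for the one with
$\Psi=\Phi^+\setminus\{\a_i\}$.

The form $\Omega$ is definite. To see this, give $u$ a value on the unit
circle away from the zeros of $p$. The block of $\Omega$ on $H$ is $S(u)$,
which is close to the identity. Now let $t$ approach $1$ on the unit circle
from the appropriate side. By Lemma \ref{lm:chi}(iii), the Hermitian part of
$h/(1-t)$ is positive definite and tends to infinity, while all other terms
stay fixed.

\begin{Def}
Fix a node $i$ and write $\a=\a_i$. For $\ell\in L$ define
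$\ell^\circ\in H_\a$ by $\chi(\ell^\circ,x)=h(\ell,x)$ for all $x\in H_\a$.
Define $\C[F]$-linear maps on $M$ as follows.
\begin{itemize}
\item $U_i$ fixes $H$ and sends $[\ell]$ to $[\ell]+\widehat{\ell^\circ}$.
\item $T_i$ acts on $H$ and on $L$ as before.
\item $U_i'$ sends $x\in H_\a$ to $x+(t-1)\hat x$. It fixes $[L]$ and each
$H_\b$ with $\b\notin\a+\Z\delta$.
\end{itemize}
We let $\sigma_i$ act on $M$ as $U_iT_iU_i'$.
\end{Def}

For $y\in H$, the map $U_i$ sends $\hat y$ to $\widehat{y-y^\circ}$. On $H_\a$
we have $\chi(x-x^\circ,\cdot)=\chi^\dagger(x,\cdot)$, so $x\mapsto x-x^\circ$
is invertible there. Also $\hat xU_i'=t\hat x$ for $x\in H_\a$. Both $U_i$ and
$U_i'$ are the identity modulo the submodule generated by these $\hat x$. So
they are invertible.

\begin{Lm}\label{lm:isom}
The map $\sigma_i$ preserves $\Omega$.
\end{Lm}

\begin{proof}
The map $T_i$ preserves $\Omega_i$, because $r_i$ preserves
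$\Phi^+\setminus\{\a\}$. We show that $U_i$ is an isometry from $\Omega$ to
$\Omega_i$, and $U_i'$ from $\Omega_i$ to $\Omega$.

Let $x,y\in H_\a$. Since $\a$ is simple, Lemma \ref{lm:chi}(ii) shows that
$\hat x$ is orthogonal to $H_\b$ for $\b\notin\a+\Z\delta$, on both sides and
for both forms. The two forms agree when one argument lies in such an $H_\b$.
So only arguments in $H_\a\oplus[L]$ matter. With $\kappa=(1-t)^{-1}$, the
definitions give the following values.
\[
\begin{array}{c|cccc}
&(\hat x,y)&(y,\hat x)&(\hat x,[\ell])&([\ell],\hat x)\\ \hline
\Omega&\chi^\dagger(x,y)&\chi(y,x)&-\kappa h(x,\ell)&(1-\kappa)h(\ell,x)\\
\Omega_i&\chi(x,y)&\chi^\dagger(y,x)&(1-\kappa)h(x,\ell)&-\kappa h(\ell,x)
\end{array}
\]
The difference $\Omega_i-\Omega$ equals $h(x,\ell)$ at $(x,[\ell])$ and
$-h(\ell,x)$ at $([\ell],x)$. It vanishes at $(x,y)$ and at $([\ell],[m])$.

For $U_i$, the two mixed cases follow from $\chi(\ell^\circ,x)=h(\ell,x)$ and
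$\chi^\dagger(x,\ell^\circ)=-h(x,\ell)$. At $([\ell],[m])$ the extra terms are
\[
-(1-\kappa)c'-\kappa c+\big(c-(1-\kappa)(c-c')\big)=0,
\]
where $c=\chi(\ell^\circ,m^\circ)$ and $c'=\chi^\dagger(\ell^\circ,m^\circ)$.
For $U_i'$, the mixed cases follow from $(1-t)\kappa=1$ and
$(1-\kappa)(t^{-1}-1)=-1$. At $(x,y)$ the extra terms are
\[
(t-1)c'+(t^{-1}-1)c+(t-1)(t^{-1}-1)\big(c'+\kappa(c-c')\big)=0,
\]
where now $c=\chi(x,y)$ and $c'=\chi^\dagger(x,y)$.
\end{proof}

\begin{Prop}\label{prop:M}
The maps $\sigma_i$ make $M$ a $\cB$-module.
\end{Prop}

\begin{proof}
Let $P_i$ be the submodule generated by the $\hat x$ with $x\in H_{\pm\a_i}$.
On $M/P_i$ the map $\sigma_i$ equals $T_i$, so $Me_i\subseteq P_i$. Let
$P_{ij}$ be generated by the $\hat x$ with $x\in H_\b$ and $\b$ a root in the
span of $\a_i,\a_j$. It is invariant under $\sigma_i^{\pm1}$ and
$\sigma_j^{\pm1}$, and the braid relation holds on $M/P_{ij}$. Suppose that it
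also holds on $P_{ij}$. Its two sides are isometries, so the difference of
their values at any vector lies in $P_{ij}$ and is orthogonal to $P_{ij}$.
This difference is zero by \eqref{eq:aniso}. Thus it remains to check the
braid relation on $P_{ij}$, and to compute $e_j$ on $P_i$.

Let $i\not\sim j$. Then $h(H_{\a_i},H_{\a_j})=0$ by Lemma \ref{lm:chi}(ii).
Applying $T_i$ gives $h(H_{-\a_i},H_{\a_j})=0$. So $\sigma_j=T_j$ on $P_i$,
and $P_ie_j=0$. The map $T_j$ preserves $H_{\a_i}$ and $\chi$, so it commutes
with $\sigma_i$ on $P_i$. The same holds with $i$ and $j$ interchanged.

Let $i\sim j$. Write $s=r_i$ and $r=r_j$, and let $x,z\in H_{\a_i}$. Then
$xrs=xT_j^{-1}T_i$, so $rs$ is an isometry from $H_{\a_i}$ onto $H_{\a_j}$.
Using Lemma \ref{lm:chi}(i), (ii) and $\bar\eps=-\eps$, we find
\begin{align*}
\chi(x,zr)&=\chi(xr+\eps x,z)=\eps\chi(x,z),&
\chi(xrs,zr)&=\eps\chi(x,z),\\
\chi(xs,z)&=\chi(x,zs-\eps z)=\eps\chi(x,z),&
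\chi(xs,zrs)&=\chi(x,zr)=\eps\chi(x,z),\\
\chi(xs,zr)&=\chi(x,zrs-\eps zr)=\eps^2\chi(x,z).
\end{align*}
The second of these is the first with $i$ and $j$ interchanged. These values
determine the maps $U_i$ and $U_j$ on the vectors below, and give
\begin{align*}
\hat x\sigma_i&=\widehat{(x-x^\circ)s},&
\hat x\sigma_j&=\widehat{xr}+\eps\hat x,&
\hat x\sigma_j\sigma_i&=\widehat{xrs},\\
\widehat{xs}\,\sigma_i&=t\hat x,&
\widehat{xs}\,\sigma_j&=\widehat{xsr}-\eps\,\widehat{xsrs},&
\widehat{xs}\,\sigma_j\sigma_i&=\widehat{xsrs}.
\end{align*}
The same formulas hold with $i$ and $j$ interchanged. For $q=\hat y\in P_i$
put $q'=\widehat{yrs}$. Put $q''=\widehat{xr}$ if $y=x$, and
$q''=\widehat{xsr}-\eps q-\eps q'$ if $y=xs$. Extend both maps
$\C[F]$-linearly. The formulas say that the hypotheses of Lemma
\ref{lm:triple}(i) hold, with $\tau$ the restriction of $\sigma_i$ to $P_i$.
As the $q,q',q''$ span $P_{ij}$, that lemma finishes the proof.
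\end{proof}

\section{Proof of Theorem \ref{th:main} and Corollary \ref{cor:main}}
\label{sec:conclusion}

For $N\ge1$, let $\cE_N\subseteq\cB$ be the $\cO$-span of the products
$\eps^jg_0e_{i_1}g_1\cdots e_{i_m}g_m$ with $g_k\in A$, $m\ge1$, and
$j+m\ge N$.

\begin{Prop}\label{prop:compare}
An element of $\cE_1$ that annihilates $M$ lies in every $\cE_N$.
\end{Prop}

\begin{proof}
We first find a spanning set of $\cE_N/\cE_{N+1}$. As
$\sigma_i^2=1+\sigma_i(e_i+\eps)$, the class of a product depends only on the
images of the $g_k$ in $W$. If $g\sigma_ig^{-1}$ maps to the reflection $s$,
write $n_s=g\sigma_ie_ig^{-1}$. Two choices of $n_s$ are conjugate under the
kernel of $A\to W$. Indeed, if $w\a_i=\a_j$, then the positive lift of $w$
conjugates $\sigma_i$ to $\sigma_j$. So $\cE_N/\cE_{N+1}$ is spanned over $\Q$
by well-defined monomials
\begin{equation}\label{eq:mon}
\eps^jn_{s_1}\cdots n_{s_m}w\qquad(w\in W,\ m\ge1,\ j+m=N).
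\end{equation}
Two distinct reflections whose walls meet are simultaneously conjugate to
simple reflections. If they are neighbors in \eqref{eq:mon}, the relations of
$\cB$ either kill the monomial or lower $m$. So the monomials whose walls are
all parallel or equal form a spanning set.

We show that a nontrivial combination $x$ of these monomials cannot agree on
$M$ with an element of $\cE_{N+1}$. This proves the proposition. Let $\cO_\mu$
be the localization of $\Q(\mu)[v]$ at $(v-1)$, a subring of $\C$. With
respect to a basis of vectors $f_y$ and $[f_y]$, the $\sigma_i^{\pm1}$ have
entries in $\cO_\mu[F]$. Let $\mathfrak m$ be the ideal of this ring generated
by $v-1$ and $t-1$. The kernel of the map $F\to\langle u\rangle$ killing $t$
is free on the $u^ktu^{-k}$. By the Magnus expansion, the graded ring of
$\mathfrak m$ therefore has a $\Q(\mu)$-basis of elements
$\eps^j\tau_{k_1}\cdots\tau_{k_m}u^l$, where $\tau_k$ is the class of
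$u^k(t-1)u^{-k}$.

At $v=1$ we have $h=0$ and $U_i=1$. So $\sigma_i\equiv r_i$ modulo
$\mathfrak m$, and $\cE_N$ acts by matrices over $\mathfrak m^N$. It suffices
to show that the matrix of $x$ is nonzero modulo $\mathfrak m^{N+1}$. Divide
its class by the least power of $\eps$ occurring in $x$, and put $\eps=0$.

At $v=1$ the second summand of $M$ is invariant, and we pass to the quotient.
There $n_s$ acts as $g\sigma_i^2g^{-1}-1$. Its class multiplies $f\in H_\b$ by
$\tau_k$ if $\b-k\delta$ vanishes on the wall of $s$, and by $0$ if there is
no such $k$. So a monomial with walls $\b=k_1,\ldots,\b=k_m$ sends
$f_y\in H_\b$ to
\[
\tau_{k_1}\cdots\tau_{k_m}f_{w^{-1}y},
\]
and monomials with walls in another direction kill $f_y$. The word in the
$\tau_k$ determines the walls. The vectors $f_{w^{-1}y}$ $(w\in W)$ are
linearly independent over $\Q$, by the choice of $\mu$. Hence the class of $x$
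does not kill $H_\b$ for a suitable $\b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Suppose that $g\in A_G$ acts trivially on $M$. By Proposition
\ref{prop:compare}, $e_i(g-1)$ lies in every $\cE_N$. By Lemma \ref{lm:V}, its
entries on $V$ lie in every power of the ideal $(v-1,t-1,b)$ of
$\cO[b,t^{\pm1}]$. So they are zero. As $y_ie_i=(t-t^{-1}-\eps)y_i$, the
element $g$ fixes every $y_i$. Theorem \ref{th:V} gives $g=1$.

Thus $A_G$ is a countable group of matrices over $\C[F]$. By Lemma
\ref{lm:isom} it preserves a definite form, so Theorem \ref{th:special} embeds
it in a compact unitary group. This settles the types $\widetilde{\rm B}_n$,
$\widetilde{\rm D}_n$, $\widetilde{\rm E}_6$, $\widetilde{\rm E}_7$,
$\widetilde{\rm E}_8$, $\widetilde{\rm F}_4$, and $\widetilde{\rm G}_2$.

The groups of types $\widetilde{\rm A}_n$ and $\widetilde{\rm C}_n$ embed in
braid groups \cite{KP,All}. Each braid group is a parabolic subgroup of a
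group of type $\widetilde{\rm D}_m$, by \cite{vdL}. Finally, the Artin group
of a disconnected diagram is the direct product of those of its components.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By Malcev's theorem, a finitely generated linear group is residually finite
and Hopfian \cite[Chapter 4]{Weh}. The last assertion is the Tits alternative
in characteristic zero \cite{Tits}.
\end{proof}

\section{Discussion}

The proof gives no reasonable value for the dimension in Theorem
\ref{th:main}. The rank of $M$ is explicit, but the integer $d$ comes from the
nested inductions of Section \ref{sec:width}. It would be interesting to know
the least dimension of a faithful representation, even in type
$\widetilde{\rm D}_4$.

Two modules were needed because positivity and unitarity occur at different
parameters. Faithfulness is read off from $V$ at real $v>1$, whereas $M$ is
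definite for $v$ on the unit circle. Budney \cite{Bud} used unitary parameters
for the Lawrence--Krammer representation of the braid group, where one module
serves both purposes. We do not decide whether the representation of
\cite{Par} is faithful on affine Artin groups. Our argument uses the positions
$k\delta$, which that representation does not have, in order to make the
spaces $Z$ in Proposition \ref{prop:traj} subalgebras.

Linearity of general Artin groups is not addressed by these methods. The
affine hypothesis is used in the description of cuts in Lemma \ref{lm:shape},
and in the existence of the module $Q$. It is also used in the finiteness of
the set of roots modulo $\delta$, which gives $M$ finite rank. Theorem
\ref{th:special} has no such restriction, and applies to any countable group
with a faithful definite representation over a free group algebra.

\begin{thebibliography}{99}

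\bibitem{AGKS} M.~Agrawal, R.~Gurjar, A.~Korwar, N.~Saxena, Hitting-sets for
ROABP and sum of set-multilinear circuits, SIAM J. Comput. 44 (2015).

\bibitem{All} D.~Allcock, Braid pictures for Artin groups, Trans. Amer. Math.
Soc. 354 (2002).

\bibitem{BS} G.T.~Barkley, D.E~Speyer, Affine extended weak order is a
lattice, arXiv:2311.05737.

\bibitem{BFKL} G.~Benkart, I.~Frenkel, S.-J.~Kang, H.~Lee, Level 1 perfect
crystals and path realizations of basic representations at $q=0$, Int. Math.
Res. Not. (2006).

\bibitem{Big} S.~Bigelow, Braid groups are linear, J. Amer. Math. Soc. 14
(2001).

\bibitem{Bud} R.~Budney, On the image of the Lawrence--Krammer representation,
J. Knot Theory Ramifications 14 (2005).

\bibitem{Cas} A.~Castella, On (twisted) Lawrence--Krammer representations,
arXiv:0803.1115.

\bibitem{CGW} A.M.~Cohen, D.A.H.~Gijsbers, D.B.~Wales, BMW algebras of simply
laced type, J. Algebra 286 (2005).

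\bibitem{CGWD} A.M.~Cohen, D.A.H.~Gijsbers, D.B.~Wales, The
Birman--Murakami--Wenzl algebras of type ${\rm D}_n$, arXiv:0704.2743.

\bibitem{CW} A.M.~Cohen, D.B.~Wales, Linearity of Artin groups of finite type,
Israel J. Math. 131 (2002).

\bibitem{Cohn} P.M.~Cohn, Free Ideal Rings and Localization in General Rings,
Cambridge University Press, 2006.

\bibitem{Dig} F.~Digne, On the linearity of Artin braid groups, J. Algebra 268
(2003).

\bibitem{Dri} V.G.~Drinfeld, Quantum groups, Proc. Internat. Congress of
Mathematicians (Berkeley, 1986).

\bibitem{DR} G.~Duchamp, C.~Reutenauer, Un crit\`ere de rationalit\'e
provenant de la g\'eom\'etrie non commutative, Invent. Math. 128 (1997).

\bibitem{Dyer} M.~Dyer, On the weak order of Coxeter groups, Canad. J. Math.
71 (2019).

\bibitem{FR} M.~Fortin, C.~Reutenauer, Commutative/noncommutative rank of
linear matrices and subspaces of matrices of low rank, S\'em. Lothar. Combin.
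52 (2004).

\bibitem{Hee} J.-Y.~H\'ee, Une d\'emonstration simple de la fid\'elit\'e de la
repr\'esentation de Lawrence--Krammer--Paris, J. Algebra 321 (2009).

\bibitem{HNRSV} S.~Hughes, T.~Ng, K.~Ragosta, N.~Scherich, Y.~Verberne,
Spherical and affine Artin groups, finite quotients, and the isomorphism
problem, arXiv:2609.27171.

\bibitem{IQS} G.~Ivanyos, Y.~Qiao, K.V.~Subrahmanyam, Non-commutative Edmonds'
problem and matrix semi-invariants, Comput. Complexity 26 (2017).

\bibitem{KP} R.P.~Kent IV, D.~Peifer, A geometric and algebraic description of
annular braid groups, Internat. J. Algebra Comput. 12 (2002).

\bibitem{Kra} D.~Krammer, Braid groups are linear, Ann. of Math. 155 (2002).

\bibitem{vdL} H.~van der Lek, The homotopy type of complex hyperplane
complements, PhD thesis, Nijmegen, 1983.

\bibitem{Lew} J.~Lewin, Fields of fractions for group algebras of free groups,
Trans. Amer. Math. Soc. 192 (1974).

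\bibitem{Lin} P.A.~Linnell, A rationality criterion for unbounded operators,
arXiv:math/9907075.

\bibitem{Long} D.D.~Long, Constructing representations of braid groups, Comm.
Anal. Geom. 2 (1994).

\bibitem{Lus80} G.~Lusztig, Hecke algebras and Jantzen's generic decomposition
patterns, Adv. Math. 37 (1980).

\bibitem{Lus} G.~Lusztig, Introduction to Quantum Groups, Birkh\"auser, 1993.

\bibitem{MS} J.~McCammond, R.~Sulway, Artin groups of Euclidean type, Invent.
Math. 210 (2017).

\bibitem{Nis} N.~Nisan, Lower bounds for non-commutative computation, Proc.
23rd ACM Symposium on Theory of Computing, 1991.

\bibitem{PS} G.~Paolini, M.~Salvetti, Proof of the $K(\pi,1)$ conjecture for
affine Artin groups, Invent. Math. 224 (2021).

\bibitem{Par} L.~Paris, Artin monoids inject in their groups, Comment. Math.
Helv. 77 (2002).

\bibitem{Row} L.H.~Rowen, Polynomial Identities in Ring Theory, Academic
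Press, 1980.

\bibitem{Tits} J.~Tits, Free subgroups in linear groups, J. Algebra 20 (1972).

\bibitem{Weh} B.A.F.~Wehrfritz, Infinite Linear Groups, Springer, 1973.

\bibitem{Zin} M.G.~Zinno, On Krammer's representation of the braid group,
Math. Ann. 321 (2001).

\end{thebibliography}

\end{document}
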